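\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem*{theorema}{Theorem A}
\newtheorem*{theoremb}{Theorem B}
\newtheorem*{theoremc}{Theorem C}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\Cr}{\mathrm{Cr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\inte}{\operatorname{int}}

\begin{document}

\title[Large deviations for almost every real polynomial]{Existence of the large deviations rate function\\ for almost every real polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Lebesgue almost every real polynomial, of any degree, satisfies the level-2 Large Deviation Principle for empirical distributions, and we identify the rate function. Neither transitivity nor hyperbolicity is assumed.
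\end{abstract}
\maketitle

\section{Introduction}

A guiding problem of smooth dynamics, put forward by Palis \cite{Pal}, is to find the statistical laws which govern almost every member of a parametrized family. The Large Deviation Principle (LDP) is a natural candidate. It states that the proportion of initial points showing a prescribed behavior up to time $n$ has a well-defined exponential rate, and it makes sense whether or not there is a physical measure.

For uniformly hyperbolic systems the LDP goes back to Takahashi \cite{Tak}, Orey \& Pelikan \cite{OP}, Kifer \cite{Kif} and Young \cite{You}. Chung, Rivera-Letelier \& Takahasi \cite{CRT} proved it for topologically exact interval maps with H\"older derivative and non-flat critical points. Takahasi \& Tsujii \cite{TT} dispensed with exactness for $S$-unimodal maps, and so covered the whole quadratic family. They also constructed a bimodal map without the LDP, and outlined how to find one among cubic polynomials. This leaves the question of whether the LDP is the rule or the exception when there are several critical points. We show that for polynomials it is the rule, in every degree.

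To state the results, extend a real polynomial $f$ of degree $d\ge2$ to $\bar\R=[-\infty,\infty]$. Let $\mathcal M$ be the space of Borel probability measures on $\bar\R$ with the weak* topology, and put
$\delta_x^n=\frac1n\sum_{k=0}^{n-1}\delta_{f^k(x)}$.
Fix a non-degenerate compact interval $X\subset\R$, which need not be invariant. Lebesgue measure is denoted by $|\cdot|$.

\begin{theorema}[level-2 LDP for almost every polynomial]
Let $d\geq2$. For Lebesgue almost every real polynomial $f$ of degree $d$, there is a lower semicontinuous function $I\colon\mathcal M\to[0,\infty]$ such that
\[\liminf_{n\to\infty}\frac1n\log|\{x\in X\colon\delta_x^n\in\mathcal G\}|\ge-\inf_{\mathcal G}I\]
for every open set $\mathcal G\subset\mathcal M$, and
\[\limsup_{n\to\infty}\frac1n\log|\{x\in X\colon\delta_x^n\in\mathcal C\}|\le-\inf_{\mathcal C}I\]
for every closed set $\mathcal C\subset\mathcal M$.
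\end{theorema}

Our conventions are $\sup\emptyset=\log0=-\infty$ and $0\cdot(-\infty)=0$. Typical quadratic maps are understood in great detail \cite{AM,Lyu}. No such description in higher degree is used or obtained here. In particular, we make no claim about physical measures.

We now describe $I$. For an invariant measure $\mu$ let $h(\mu)$ be its entropy, and put
\[\chi^+(\mu)=\int\max\Big\{0,\lim_{n\to\infty}\frac1n\log|Df^n|\Big\}d\mu,\qquad F(\mu)=h(\mu)-\chi^+(\mu),\]
the integrand being $0$ at $\pm\infty$. The free energy $F$ is affine and bounded, and $F\le0$ by Ruelle's inequality. Let $\mathcal A$ be the set of limits of sequences $\delta_{x_k}^{n_k}$ with $x_k\in X$ and $n_k\to\infty$. Then
\begin{equation}\label{rate}
I(\mu)=-\inf_{\mathcal G\ni\mu}\ \sup_{\mathcal G\cap\mathcal A}F,
\end{equation}
where $\mathcal G$ runs over open sets. This is the formula of \cite{CRT,TT} with $F$ restricted to $\mathcal A$. The restriction matters because, for instance, no orbit can share its time between two sinks. Thus $I$ need not be convex. A similar restriction appears for reducible Markov chains \cite{Dau}.

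Theorem~A follows from a criterion in terms of critical orbits. By a {\it family} we mean a sequence of non-empty, uniformly bounded Borel sets $A_n\subset\R$, indexed by an infinite set of positive integers. It has {\it type} $(\mu,w)$ if $\delta_x^n\to\mu$ uniformly over $x\in A_n$ and $\frac1n\log|A_n|\to w\in[-\infty,0]$. A measure $\mu$ is {\it costless on} a compact set $\Lambda$ if there is a family of type $(\mu,0)$ such that $\dist(f^j(x),\Lambda)\to0$ uniformly over $x\in A_n$ and $0\le j<n$. Write $\Cr$ for the set of real critical points, and consider the following conditions.
\begin{itemize}
\item[(H0)] All complex critical points are simple and all real periodic orbits are hyperbolic. No point of $\Cr\cup\partial X$ is preperiodic, and $f^n(\Cr)\cap\Cr=\emptyset$ for $n\geq1$.
\item[(H1)] $\dist(f^n(c),O)\ge e^{-o(n)}$ for every $c\in\Cr$ and every real repelling periodic orbit $O$.
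\item[(H2)] If $c\in\Cr$ is non-recurrent and lies in the Julia set, then
(a) $\dist(f^n(c),\Cr)\ge e^{-o(n)}$, and
(b) every accumulation point of $\delta_c^n$ lies in the closed convex hull of the measures costless on $\omega(c)$.
\end{itemize}

\begin{theoremb}[a criterion for the LDP]
If $f$ satisfies {\rm(H0)--(H2)}, then the level-2 LDP holds with the rate function \eqref{rate}.
\end{theoremb}

\begin{theoremc}[critical orbits of typical polynomials]
Lebesgue almost every real polynomial of degree $d$ satisfies {\rm(H0)--(H2)}.
\end{theoremc}

Four sections follow. In \S2 we collect estimates for a single map. Theorem~B is proved in \S3 and \S4, and Theorem~C in \S5.

Because of the fold, following a critical orbit is abnormally cheap. This does no harm if the passage can be repeated. There are two kinds of passage which cannot. One goes through a critical point to which the orbit never returns, as in the example of \cite{TT}, and is controlled by (H2). The other follows a critical orbit to the edge of an invariant Cantor set and then falls off, and is controlled by (H1).

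The difficulty in Theorem~C is that no expansion along critical orbits is available. We split time at the moment when the derivative of the critical orbit with respect to the parameter becomes exponentially large. From then on the orbit behaves like that of a random point, by a counting argument based on the method of Yomdin \cite{Yom}. Before that moment we use a finite-time transversality estimate. It combines potential theory with Thurston's push-forward of quadratic differentials, as used for transversality by Tsujii \cite{Tsu} and Levin \cite{Lev}. This step relies on the basin of infinity, and we do not treat non-polynomial families.

\section{Preliminaries}
In \S2.1 we estimate derivatives, in \S2.2 we describe the transitive pieces of the dynamics, and in \S2.3 we show that contraction is rare. Families are discussed in \S2.4. Throughout, $f$ satisfies (H0), $D(x,r)=(x-r,x+r)$, and $C$ denotes positive constants independent of $n$.

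\subsection{Distortion estimates}
Fix $R$ such that $|f(x)|\ge2|x|$ for $|x|\ge R$, and a bound $L\ge2$ for $|f'|$ and $|f''|$ on $[-R-1,R+1]$. The estimates below concern only intervals whose relevant iterates lie in $[-R-1,R+1]$. By Fatou's theorem there are finitely many attracting cycles. Fix a forward invariant open set $\T\subset\bar\R$ which contains the real ones and $\{|x|>R\}$, and whose closure lies in the basins of these cycles and of infinity.

A {\it pullback} of an interval $D$ by $f^n$ is a component of $f^{-n}(D)$. It is {\it diffeomorphic} if it contains no critical point of $f^n$.

\begin{lemma}\label{shrink}
For any $\eta>0$ there is $\delta>0$ such that if $T$ is an interval, $|f^n(T)|\le\delta$ and $f^n(T)\not\subset\T$, then $|T|\le\eta$.
\end{lemma}
\begin{proof}
Otherwise there are intervals $T_k$, containing a common non-degenerate interval $T$, and $n_k\to\infty$ with $|f^{n_k}(T_k)|\to0$ and $f^{n_k}(T_k)\not\subset\T$. By the contraction principle and the absence of wandering intervals \cite[Chapter~IV]{dMvS}, all points of $T$ are asymptotic to periodic orbits. Only countably many are asymptotic to repelling ones. Hence $f^{n_k}(T_k)\subset\T$ for large $k$, a contradiction.
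\end{proof}

We use the Koebe principle \cite[Chapter~IV, \S1--3]{dMvS} in the following form. For any $\theta>0$ there is $\eta>0$ such that if $T$ is a diffeomorphic pullback of $D(z,2r)$ by $f^m$ and $|f^j(T)|\le\eta$ for $j\le m$, then the distortion of $f^m$ on $T\cap f^{-m}(D(z,r))$ is at most $Ce^{\theta m}$. By Lemma~\ref{shrink}, this distortion is $e^{o(n)}$ if $m\le n$, $r\to0$ and $D(z,2r)\not\subset\T$.

We also use the Landau--Kolmogorov inequality: for $g\in C^r[0,1]$ and $b\geq1$,
\begin{equation}\label{LK}
|g|\le a,\ \ |g^{(r)}|\le ab^r\quad\Longrightarrow\quad|g^{(s)}|\le C_rab^s\ \text{ for }0\le s\le r.
\end{equation}
The next lemma takes the place of the Uniform Scale Lemma of \cite{CRT}.

\begin{lemma}\label{markov}
For any $\theta>0$ there is $\eta>0$ such that if $W$ is an interval and $|f^j(W)|\le\eta$ for $0\le j\le n$, then $\sup_W|Df^n|\le Ce^{\theta n}/|W|$.
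\end{lemma}
\begin{proof}
Choose $r\geq2$ with $(L+1)^{1/r}\le e^\theta$. Let $g_j$ be $f^j|_W$, reparametrized affinely by $[0,1]$. We claim that $|g_j^{(r)}|\le\eta(L+1)^j$. If this holds for $j$, then \eqref{LK} applied to $g_j-g_j(0)$ gives $|g_j^{(s)}|\le C_r\eta(L+1)^{js/r}$ for $1\le s\le r$. Apart from $f'(g_j)g_j^{(r)}$, each term of $g_{j+1}^{(r)}$ contains at least two derivatives of $g_j$, of total order $r$. So $|g_{j+1}^{(r)}|\le(L+C\eta)\eta(L+1)^j$, and the claim follows for small $\eta$. The case $s=1$, $j=n$ gives the lemma.
\end{proof}

\subsection{Classes}
A {\it cycle of intervals} is a finite union $M$ of disjoint non-degenerate closed intervals in $\bar\R$ which $f$ maps cyclically onto one another. Let $B(M)$ be the set of points of $M$ all of whose neighborhoods in $M$ have dense orbit in $M$. It is closed and forward invariant. We use two results of Blokh \cite[\S1.2, Theorem~4.1 and Lemma~8.3]{Blo}. An infinite $\omega$-limit set is contained either in cycles of intervals of arbitrarily large period, or in some $B(M)$. An infinite $B(M)$ contains infinitely many periodic points.

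Let $O$ be a real repelling orbit of period $\pi$. For $p\in O$, let $U_p$ be the interval $\bigcup_nf^{2\pi n}(D(p,r))$, where $r$ is small. Put
\[U=\bigcup_{p\in O}\inte U_p,\qquad M=\overline U,\qquad B=B(M).\]
Then $M$ is a cycle of intervals, $O\subset B$, and $B$ misses the attracting basins. We call $B$ a {\it class}. Let $\mathcal K$ be the set of non-degenerate compact intervals contained in some $\inte U_p$. A member of $\mathcal K$ whose interior meets $B$ is a {\it base interval}.

\begin{lemma}\label{class}
Let $T\subset M$ be a non-degenerate interval.
\begin{itemize}
\item[(a)] The set $M\setminus U$ is finite. Each of its points lies in $\T$ or equals $f^j(c)$ with $c\in\Cr$ and $j\ge1$.
\item[(b)] If $T$ contains a point whose orbit closure meets $B$ in an infinite set, then $\inte T$ meets $B$.
\item[(c)] If $\inte T$ meets $B$, then each member of $\mathcal K$ is contained in an iterate of $T$.
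\item[(d)] $f^{-1}(B)\cap M=B$.
\end{itemize}
\end{lemma}
By (a) and (H0), $U$ contains every point of $M$ that is eventually mapped onto a repelling orbit, and every critical point in $B$. Moreover, each $y\in B$ has an iterate $f^k(y)\in U$ with $Df^k(y)\ne0$. By (b) and (c), $B$ lies in the Julia set.
\begin{proof}
(a) Finiteness is clear. Let $Z$ be the set of iterated preimages in $M$ of a point $e\in M\setminus U$. Non-critical points of $U$ are mapped into $U$. So if $Z$ meets $U$, then $e$ is a forward image of a critical point. Otherwise $Z$ is finite, and since $f(M)=M$ it is a periodic orbit with no other preimage in $M$. If $Z$ were repelling, it would have small neighborhoods in $M$ that are backward invariant in $M$. These would miss $U$, because every point of $U$ has a backward orbit in $M$ converging to $O$. This contradicts $e\in\overline U$.

(b), (c) These are clear if $B=O$. If $B\neq O$, the same argument shows that $O$ has a preimage in $M\setminus O$, and hence infinitely many iterated preimages in $M$. By (a) and (H0), any neighborhood of such a preimage has an iterate containing a neighborhood of a point of $O$. So these preimages lie in $B$.

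By Lemma~\ref{shrink}, the iterates of $T$ not contained in $\T$ have length bounded below. Hence, if the orbit of $T$ is dense in $M$, then the orbit of $\inte T$ omits only finitely many points of $M\setminus\overline\T$. Thus $\inte T$ contains a preimage of $O$, and both conclusions hold. If the orbit is not dense, then the interiors of the iterates miss $B$. Those not contained in $\T$ then lie in the closures of finitely many components of $\R\setminus B$, so neither hypothesis holds.

(d) Let $y\in M$ and $f(y)\in B$. If $y$ is not preperiodic, use (b). Otherwise $y$ is a non-critical point of $U$, and $f$ maps neighborhoods of $y$ onto neighborhoods of $f(y)$.
\end{proof}

Given $\varepsilon>0$, call a cycle of intervals {\it small} if all its components have length at most $\varepsilon$. Call a class $B(M)$ {\it large} if $M$ is not small.

\begin{lemma}\label{decomp}
There are finitely many large classes. Every $y\in\R$ is eventually mapped into $\T$, into the interior of a small cycle, or into a large class. If $B(M)$, $B(M')$ are classes and $y\in M\setminus B(M)$ is eventually mapped into $B(M')$, then $M'\subsetneq M$.
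\end{lemma}
\begin{proof}
By Lemma~\ref{shrink}, cycles which are neither small nor have a component in $\T$ have bounded period. If $f^k$ maps a closed interval onto itself, then each endpoint is fixed by $f^{2k}$, or is the image of a critical point of $f^k$ under $f^k$ or $f^{2k}$. This gives the first assertion.

Suppose $y$ never enters $\T$. If $\omega(y)$ is finite, then $y$ lands on a repelling orbit, and so in a class. If $\omega(y)$ is infinite and lies in cycles of arbitrarily large period, then $y$ enters the interior of a small one. Otherwise $\omega(y)$ is an infinite subset of some $B(M)$. A periodic point in $B(M)\cap\inte M$ shows that $B(M)$ is a class, and $y$ lands in it by Lemma~\ref{class}(b). If a class $B(M)$ is not large, its points enter $U\subset\inte M$. This proves the second assertion.

In the third, some iterate of $y$ lies in $B(M')\cap\inte M$ by Lemma~\ref{class}(a). Hence $M'\subset M$, and Lemma~\ref{class}(d) excludes equality.
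\end{proof}

\subsection{Contraction is rare}
The first lemma is a variant of Przytycki's estimate on return times \cite{Prz}.

\begin{lemma}\label{return}
Let $\kappa>0$, and let $\beta>0$ be small enough. For large $n$, if $y\notin\T$, $1\le k\le\beta n$ and $D=D(y,2e^{-\kappa n})$ meets $f^k(D)$, then $|Df^k(y)|>e^{-\kappa}$.
\end{lemma}
\begin{proof}
For small $\beta$, the first $k$ iterates of $D'=D(y,e^{-\kappa n/2})$ are short, $Df^k$ varies by $o(1)$ on $D'$, and $|f^k(y)-y|=o(|D'|)$. If $|Df^k(y)|\le e^{-\kappa}$, then $f^k$ contracts $D'$ into itself. So $y$ is $o(1)$-close to an attracting periodic point, contrary to $y\notin\T$.
\end{proof}

The {\it chain} of an interval $T_m\ni f^m(x)$ along $x$ consists of its pullbacks $T_j\ni f^j(x)$ by $f^{m-j}$, $0\le j\le m$. Its {\it order} is the number of $j<m$ for which $T_j$ meets $\Cr$.

\begin{lemma}\label{order}
Given $N,\kappa,A$, there are $\gamma,\eta,A'>0$ such that the following holds for large $n$. Suppose $m\le n$, $r\ge e^{-An}$ and $|f^m(x)-z|\le e^{-\kappa n}r$, and suppose the chain $(T_j)$ of $D(z,r)$ along $x$ has order at most $N$ and lengths at most $\eta$. Then there are $m'\le m$, $z'\in\Cr\cup\{z\}$ and $r'\ge e^{-A'n}$ such that $D(z',r')\subset T_{m'}$, $|f^{m'}(x)-z'|\le e^{-\gamma n}r'$, and the chain of $D(z',r')$ along $x$ has order $0$.
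\end{lemma}
\begin{proof}
We use induction on $N$, the case of order $0$ being trivial. Let $(T_j')$ be the chain of $D(z,e^{-\kappa n/2}r)$. If it has smaller order than $(T_j)$, apply the induction hypothesis to it. Otherwise let $j<m$ be the last time at which $T_j$ contains a critical point $c$. Then $c\in T_j'$ too. By the Koebe principle, $T_{j+1}$ contains the $e^{\kappa n/3}\rho^2$-neighborhood of $T'_{j+1}$, where $\rho^2=|T'_{j+1}|\geq L^{-n}e^{-\kappa n}r$. Since $c$ is simple, $|f^j(x)-c|\le C\rho$ and $D(c,e^{\kappa n/7}\rho)\subset T_j$. The chain of this last interval has order at most $N-1$, and we apply the induction hypothesis to it.
\end{proof}

Define
\[\lambda_n(x)=\max\Big\{-1,\ \frac1n\min_{0\le i\le j\le n}\log|Df^{j-i}(f^i(x))|\Big\}\in[-1,0].\]

\begin{lemma}\label{rare}
For any $\kappa\in(0,1)$ there is $\gamma>0$ such that for large $n$,
\[|\{x\colon f^n(x)\notin\T,\ \lambda_n(x)\le-\kappa\}|\le e^{-\gamma n}.\]
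\end{lemma}
\begin{proof}
Let $x$ belong to this set and write $x_j=f^j(x)$. Choose $i<m\le n$ with $|Df^{m-i}(x_i)|\le e^{-\kappa n}$, and put
$\phi_j=\log|Df^{j-i}(x_i)|+\kappa(j-i)/4$.
Then $\phi_i=0$ and $\phi_m\le-3\kappa n/4$. Let $t$ be the last time in $[i,m)$ with $\phi_t\ge-\kappa n/2$.

Either $\phi_t\le-\kappa n/4$, or $|f'(x_t)|\le e^{-\kappa n/4}$. In both cases $|x_t-z|\le e^{-\kappa n/5}$ for some $z$ in
$Z_n=\{f^k(c)\colon c\in\Cr,\ 0\le k\le n\}$.
In the first case this is because otherwise $D(x_t,e^{-\kappa n/5})$ would pull back diffeomorphically to $x_i$, and the Koebe principle would give $|Df^{t-i}(x_i)|\ge e^{-\kappa n/5-o(n)}$.

Put $D=D(z,e^{-\kappa n/10})$. Suppose $f^k(D)$ meets $D$ for some $1\le k\le\beta n$, with $\beta$ small. Then $\phi_{t+k}\le\phi_t$: for $t+k\le m$ by the choice of $t$, and otherwise because $\phi_{t+k}\le\phi_m+k(\log L+\kappa)$. So $|Df^k(x_t)|\le e^{-\kappa/4}$, contradicting Lemma~\ref{return} with $\kappa/10$ in place of $\kappa$. Therefore each critical orbit visits $D$ at most $1+1/\beta$ times in $n$ steps, and the chain of $D$ along $x$ has bounded order.

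Lemma~\ref{order} now provides $m'$, $z'\in Z_n$ and $r'$. Round $r'$ down to a power of $2$. There are then $O(n^3)$ possible triples. For each, the diffeomorphic pullbacks of $D(z',r')$ are disjoint, and by the Koebe principle the points in question occupy an exponentially small fraction of each pullback.
\end{proof}

\subsection{Families}\label{fam}
To {\it refine} a family is to pass to a subsequence and replace $A_n$ by non-empty subsets of measure at least $e^{-o(n)}|A_n|$. By the pigeonhole principle and a diagonal argument, after refining, a given function with polynomially many values is constant on $A_n$, and a given function with values in a compact metric space converges uniformly. We refine without comment.

Suppose $t\le n$, $z\notin\T$ and $f^t(A_n)\subset D(z,r_n)$, where $r_n=e^{-o(n)}$ tends to $0$. Suppose also that the pullbacks of $D(z,2r_n)$ by $f^t$ which meet $A_n$ are diffeomorphic. Let $A_n'$ be the union of the pullbacks of $D(z,r_n)$ which meet $A_n$. The Koebe principle gives
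\begin{equation}\label{cut}
|A_n|\le e^{o(n)}|A_n'|\,|f^t(A_n)|.
\end{equation}
By Lemma~\ref{shrink}, each orbit from $A_n'$ is $o(1)$-close to an orbit from $A_n$ up to time $t$.

\section{Large deviations lower bound}
In this section we obtain lower bounds by concatenating horseshoes. That they are optimal is shown in \S4. We fix $\varepsilon>0$, and equip $\mathcal M$ with the Kantorovich distance for the metric $|\arctan x-\arctan y|$.

\subsection{Key lower bound}
A {\it horseshoe} on a compact interval $K$ consists of $\tau\ge1$ and a finite collection $\mathcal W$ of disjoint compact subintervals $W$ of $K$ with $f^\tau(W)\supset K$. Its {\it weight} is
\[w=\frac1\tau\log\sum_{W\in\mathcal W}b_W^{-1},\qquad b_W=\max_W|Df^\tau|\ge1.\]
It {\it represents} $\nu$ if $\dist(\delta_x^\tau,\nu)\le\varepsilon$ for all $x\in\bigcup\mathcal W$. A {\it terminal interval} is a compact interval $K$ contained in $\T$ or in a small cycle. It has weight $0$, and represents $\nu$ if $\limsup_n\sup_{x\in K}\dist(\delta^n_x,\nu)\le\varepsilon$. All these intervals are non-degenerate.

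A {\it route} from an interval $K_0$ is a finite sequence of horseshoes on intervals $K_1,\dots,K_s$, the last of which may be replaced by a terminal interval, such that each $K_i$ is contained in an iterate of $K_{i-1}$. Let $w_i$ denote their weights. Take the supremum of $\sum\rho_iw_i$ over all routes from $K_0$ and all convex decompositions $\mu=\sum\rho_i\nu_i$ in which the $i$-th stage represents $\nu_i$. Let $S(K_0,\mu)$ be the upper semicontinuous regularization in $\mu$ of this supremum.

\begin{prop}\label{low}
Let $\mathcal G$ be the open ball of radius $2\varepsilon$ about $\mu$. Then
\begin{align}
\tag{a}\liminf_{n\to\infty}\frac1n\log|\{x\in X\colon\delta_x^n\in\mathcal G\}|&\ge S(X,\mu),\\
\tag{b}\sup_{\mathcal G\cap\mathcal A}F&\ge S(X,\mu)-\theta(\varepsilon),
\end{align}
where $\theta(\varepsilon)\to0$ as $\varepsilon\to0$.
\end{prop}
\begin{proof}
Take a route from $X$ with $\dist(\sum\rho_i\nu_i,\mu)<\varepsilon/2$. For a horseshoe on $K$ and a Borel set $E\subset K$, we have $|\bigcup\mathcal W\cap f^{-\tau}(E)|\ge e^{\tau w}|E|$. Likewise, the passage from $K_{i-1}$ to $K_i$ loses only a constant factor. Consider the points of $X$ which follow the route and make $\lfloor\rho_in/\tau_i\rfloor$ turns in the $i$-th horseshoe. Applying these inequalities from the last stage backwards, we see that they have measure at least $C^{-1}\exp(n\sum\rho_iw_i)$. For large $n$ their empirical measures lie in $\mathcal G$. This proves (a).

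Among these points choose one whose itinerary in each horseshoe is an initial segment of a fixed generic sequence for the Bernoulli measure with probabilities $p_W$ proportional to $b_W^{-1}$. As $n\to\infty$ we obtain an accumulation point $\sum\rho_i\mu_i\in\mathcal G\cap\mathcal A$. For a horseshoe stage with $\rho_i>0$,
\[\tau h(\mu_i)\ge-\sum p_W\log p_W\quad\text{and}\quad\tau\chi^+(\mu_i)\le\sum p_W\log b_W,\]
so $F(\mu_i)\ge w_i$. For a terminal stage, $\chi^+(\mu_i)=0$ in the case of $\T$, and $\chi^+(\mu_i)\le\theta(\varepsilon)$ by Lemma~\ref{markov} in the case of a small cycle. Since $F$ is affine, (b) follows.
\end{proof}

\subsection{Concatenation in a class}
If an iterate of $T$ contains $T'$, then $S(T,\cdot)\ge S(T',\cdot)$. By Lemma~\ref{class}(c), $S(K,\cdot)$ is therefore the same function $S_B$ for all base intervals $K$ of a class $B$, and
\begin{equation}\label{mono}
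S_B\ge S(K',\cdot)\quad\text{for every }K'\in\mathcal K.
\end{equation}
We say that $(\nu,w)\in\mathcal M\times\R$ is {\it available} in $B$ if
\[S_B(\rho\nu+(1-\rho)\mu)\ge\rho w+(1-\rho)S_B(\mu)\quad\text{for all }\mu\in\mathcal M,\ \rho\in[0,1].\]
The available pairs form a convex set, which is closed because $S_B$ is upper semicontinuous. If a horseshoe on a base interval represents $\nu$ and has weight at least $w$, then $(\nu,w)$ is available, since this horseshoe can be put in front of any route from that interval.

\section{Large deviations upper bound}
In this section we assume (H0)--(H2). In \S4.1 we deduce Theorem~B from Proposition~\ref{up}, whose proof occupies the remaining subsections.

\subsection{Key upper bound}
Let $P(y,\mu)$ be the supremum of $\max\{w,F(\mu)\}$ over all families of type $(\mu,w)$ which shrink to the point $y$.

\begin{prop}\label{up}
Let $T$ be a non-degenerate interval and $y\in T$. If $y$ is preperiodic, assume $y\in\inte T$. Then $P(y,\cdot)\le S(T,\cdot)$.
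\end{prop}

\begin{proof}[Proof of Theorem~B]
By (H0), Proposition~\ref{up} applies to $T=X$ and every $y\in X$, for every $\varepsilon>0$.

Let $\mathcal C$ be closed, and suppose that the upper limit $w$ in Theorem~A is not $-\infty$. Refining the sets $\{x\in X\colon\delta^n_x\in\mathcal C\}$ gives a family of type $(\mu,w)$, with $\mu\in\mathcal C$, which shrinks to a point of $X$. So $w\le S(X,\mu)$. Proposition~\ref{low}(b) with $\varepsilon\to0$ yields $w\le-I(\mu)$.

Let $\mathcal G$ be open and $\mu\in\mathcal G\cap\mathcal A$. Then $F(\mu)\le P(y,\mu)\le S(X,\mu)$ for some $y\in X$. By Proposition~\ref{low}(a) with small $\varepsilon$, the lower limit in Theorem~A is at least $F(\mu)$. Finally, $\sup_{\mathcal G\cap\mathcal A}F=-\inf_{\mathcal G}I$.
\end{proof}

\subsection{Orbits staying near a class}

\begin{prop}\label{stay}
Let $B$ be a class and $\theta>0$. There is an open set $N\supset B$ with the following properties.
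\begin{itemize}
\item[(a)] If a family has type $(\nu,w)$ with $w>-\infty$, and $f^j(A_n)\subset N$ for $0\le j<n$, then $(\nu,w-\theta)$ is available.
\item[(b)] If $\nu$ is invariant and its support lies in $N$, then $(\nu,F(\nu)-\theta)$ is available.
\end{itemize}
\end{prop}
\begin{proof}
Cover $B$ by the interiors of finitely many compact intervals $Y_i$, each of which is mapped by some iterate of $f$ diffeomorphically into the interior of a base interval. Choose $\eta<\varepsilon/2$ as in Lemma~\ref{markov}, and smaller than the distance from each of these images to the ends of its base interval. By Lemma~\ref{shrink}, choose $\delta$ so that all pullbacks of $D(b,\delta)$, $b\in B$, have length at most $\eta$.

There are finitely many $b\in B$ for which $(b-\delta,b)$ or $(b,b+\delta)$ lies in $M\setminus B$, and they are preperiodic by Lemma~\ref{class}(b). Let $Q$ be the union of their orbits and $O$. Each $b\in B\setminus Q$ has an open neighborhood $V_b\subset D(b,\delta)$ such that every interval in $M$ which meets $V_b$ and has $b\pm\delta$ as an endpoint contains a fixed compact interval $T_b^\pm$ whose interior meets $B$. Let $V$ be an open neighborhood of $Q$, so small that an orbit follows the orbit of a point of $Q$, with bounded distortion, as long as it stays in $V$. Choose $N$ so that $\overline N$ lies in $\bigcup\inte Y_i$, and also in the union of $V$ and finitely many $V_b$.
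\smallskip

\noindent{\bf Step 1.} We first prove the conclusion of (a) assuming only that $A_n\subset Y_i$ and $f^{n-1}(A_n)\subset V_b$. Replace $A_n$ by its diffeomorphic image in the base interval $K$. Then $f^m(A_n)\subset V_b$ with $m=n-O(1)$.

The pullbacks $W$ of $D(b,\delta)$ by $f^m$ which meet $A_n$ are disjoint and lie in $K$. Each $f^m(W)$ lies in $M$, meets $V_b$ and has $b+\delta$ or $b-\delta$ as an endpoint. We may assume the sign is the same for all $W$. By Lemma~\ref{class}(c), $f^k(T^\pm_b)\supset K$ for some $k$. So suitable compact subintervals of the $W$ form a horseshoe on $K$ with $\tau=m+k$, which represents $\nu$ for large $n$. By Lemma~\ref{markov} its weight is at least
\[\frac1\tau\log\sum_WC^{-1}e^{-\theta m}|W|\ge w-\theta-o(1).\]

\noindent{\bf Step 2.} In the general case of (a), let $t\le n$ be least such that $f^j(x)\in V$ for $t\le j<n$. We may assume $t$ is constant on $A_n$ and $t/n\to\rho$. If $t\geq1$, then $f^{t-1}(A_n)$ lies in $\overline N\setminus V$, which is a compact subset of $\bigcup V_b$. So Step~1 settles the case $\rho=1$.

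Suppose $\rho<1$. From time $t$ on, the orbits follow a point $q\in Q$, which lands on a repelling orbit in $B$. Let $\nu_0$ be the invariant measure on that orbit and $\chi$ its exponent. The pair $(\nu_0,-\chi)$ is available, by the one-branch horseshoes on small intervals about a point of the orbit. Moreover $f^t(A_n)\subset D(q,Ce^{-\chi(n-t)})$.

By (H1) there is $r_n=e^{-o(n)}$, tending to $0$, such that $D(q,2r_n)$ contains no $f^j(c)$ with $c\in\Cr$ and $1\le j\le n$. Hence \eqref{cut} gives
$|A_n|\le e^{o(n)}e^{-\chi(n-t)}|A_n'|$.
If $\rho>0$, we may assume that the sets $A_n'$, indexed by $t$, form a family of some type $(\nu_1,w_1)$, and Step~1 applies to it. In any case
\[\nu=\rho\nu_1+(1-\rho)\nu_0,\qquad w\le\rho w_1-(1-\rho)\chi,\]
and (a) follows by convexity.
\smallskip

\noindent{\bf Step 3.} To prove (b), suppose first that $\nu$ is ergodic. Let $\theta'>0$, and let $\eta'>0$ be small. By Katok's entropy formula \cite{Kat} and Birkhoff's theorem, for large $n$ there is an $(n,3\eta')$-separated set of at least $e^{(h(\nu)-\theta')n}$ points in the support of $\nu$ with $\delta_x^n$ close to $\nu$. Applying Birkhoff's theorem also to $x\mapsto\log\sup_{D(x,\eta')}|f'|$, we may assume that each point lies in an interval of length $e^{-(\chi^+(\nu)+\theta')n}$ whose first $n$ iterates have length at most $\eta'$. These intervals are disjoint. Letting $\theta',\eta'\to0$ slowly, we obtain a family as in (a) with $w\ge F(\nu)$. In general $(\nu,F(\nu))$ is the barycenter of the corresponding pairs for the ergodic components, and the set of available pairs is closed and convex.
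\end{proof}

\subsection{Entering a class}
We call a class $B$ {\it good} if $P(y,\cdot)\le S_B$ for all $y\in B\cap U$. This inequality then holds for all $y\in B$, since $P(y,\cdot)\le P(f^k(y),\cdot)$ whenever $Df^k(y)\ne0$.

\begin{lemma}\label{enter}
Proposition~\ref{up} holds for every $y$ which is eventually mapped into $\T$, into the interior of a small cycle, or into a good class.
\end{lemma}
\begin{proof}
Let $(A_n)$ be a family of type $(\mu,w)$ shrinking to $y$. In the first case, $\mu$ is the invariant measure on the cycle attracting $y$. In the second, $\mu$ gives equal mass to the components of the small cycle. In both cases an iterate of $T$ contains a terminal interval representing $\mu$, so $S(T,\mu)\ge0\ge P(y,\mu)$.

In the third case let $k$ be least with $v=f^k(y)\in B\cap U$. By Lemma~\ref{class}(b),(c) and the assumption on $T$, we have $S(T,\cdot)\ge S_B$. Also $F(\mu)\le P(v,\mu)\le S_B(\mu)$. It remains to prove $w\le S_B(\mu)$, and for this we may assume $w>-\infty$ and $Df^k(y)=0$.

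The orbit of $y$ then passes through exactly one critical point $c$, and $c\notin B$ by the choice of $k$. Since $\omega(c)\subset B$, condition (H2) applies to $c$. Near $y$, the map $f^k$ is a quadratic fold. Points with $|f^k(x)-v|\le e^{-An}$ are negligible for large $A$, so we may assume $r\le|f^k(x)-v|<2r$ on $A_n$, with $r=r(n)\to0$. Then $|A_n|\le C|f^k(A_n)|/r$.

By (H2)(a) there is $\varrho=e^{-o(n)}$, tending to $0$, with $\dist(f^j(v),\Cr)\ge n\varrho$ for $j\le n$. Let $t$ be the first time at which $|f^t(D(v,2r))|>\varrho$, or $t=n$ if there is no earlier one. Then $f^t$ has bounded distortion on $D(v,2r)$, and the orbits from this interval are $o(1)$-close to that of $v$ up to time $t$. If $t<n$, it follows that
\[|A_n|\le C\varrho^{-1}|f^{k+t}(A_n)|.\]
We may assume $t/n\to\rho$. If $\rho<1$, the sets $f^{k+t}(A_n)$, indexed by $n-t$, form a family of some type $(\mu',w')$ which shrinks to a point of $B$. Thus
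\[\mu=\rho\nu+(1-\rho)\mu',\qquad w\le(1-\rho)w'\le(1-\rho)S_B(\mu'),\]
where, if $\rho>0$, $\nu$ is an accumulation point of the empirical measures of $c$. By (H2)(b) and Proposition~\ref{stay}(a) with $\theta\to0$, the pair $(\nu,0)$ is available. Hence $w\le S_B(\mu)$.
\end{proof}

\subsection{Leaving a class}

\begin{lemma}\label{leave}
If Proposition~\ref{up} holds for all points of $U\setminus B$, then the class $B$ is good.
\end{lemma}
\begin{proof}
Let $\theta>0$ and take $N$ from Proposition~\ref{stay}. Choose an open set $N'\supset B$ with $\overline{N'}\subset N$, so small that $\overline{N'}\cup f(\overline{N'})$ misses $\T$ and the finite set $(\Cr\cup(M\setminus U))\setminus B$.

Let $(A_n)$ be a family of type $(\mu,w)$ shrinking to a point of $B\cap U$, so that $A_n\subset M$ for large $n$. Let $t$ be the first time of exit from $N'$, or $t=n$ if there is no earlier one. We may assume $t$ is constant on $A_n$ and $t/n\to\rho$. If $t=n$, Proposition~\ref{stay} gives $\max\{w,F(\mu)\}\le S_B(\mu)+\theta$.

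Otherwise we may assume that $f^t(A_n)$ shrinks to a point $y'$, which lies in $U\setminus B$. Choose $r_n=e^{-o(n)}$, tending to $0$, with $f^t(A_n)\subset D(y',r_n)$. Before time $t$, the chain of $D(y',2r_n)$ along a point of $A_n$ is $o(1)$-close to $N'$. So it can contain only critical points in $B$. It contains none, since their orbits stay in $B$, away from $y'$. Thus \eqref{cut} applies, and
\[\mu=\rho\nu+(1-\rho)\mu',\qquad w\le\rho w_1+(1-\rho)w'.\]
Here $(\nu,w_1)$ is the type of $A_n'$ indexed by $t$, and $(\mu',w')$ is that of $f^t(A_n)$ indexed by $n-t$. Terms with coefficient zero are omitted.

By Proposition~\ref{stay}, $(\nu,\max\{w_1,F(\nu)\}-\theta)$ is available. By the hypothesis and \eqref{mono}, $\max\{w',F(\mu')\}\le S_B(\mu')$. Since $F$ is affine, again $\max\{w,F(\mu)\}\le S_B(\mu)+\theta$. Let $\theta\to0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{up}]
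Order the finitely many large classes $B(M)$ by inclusion of the cycles $M$. If all large classes below $B$ are good, then Lemmas~\ref{decomp} and \ref{enter} give the hypothesis of Lemma~\ref{leave}, so $B$ is good. By induction every large class is good, and Lemmas~\ref{decomp} and \ref{enter} finish the proof.
\end{proof}

\section{Critical orbits of almost every polynomial}
In \S5.1 we deduce Theorem~C from two propositions. The first is proved in \S5.2, and the second in \S5.3 and \S5.4.

\subsection{Key estimates}
Each relation forbidden by (H0) implies the vanishing of one of countably many resultants, which are polynomials in the coefficients of $f$. None vanishes identically. Indeed, if $g$ has simple critical points and $a$ is large, then the critical points and $\partial X$ escape monotonically under $g+a$, and all cycles of $g+a$ are repelling. So (H0) holds almost everywhere.

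Under (H0), real critical and periodic points depend analytically on the coefficients. Let $\nabla$ denote the gradient in the coefficients, with the maximum norm. Let $c\in\Cr$ be a point whose orbit never enters $\T$, and let $\zeta$ be a real critical or periodic point. Put
\[\xi_j=f^{j+1}(c),\qquad g_m=\xi_m-\zeta,\qquad\mathcal D=|g_m|+|\nabla g_m|+e^{-An},\]
where $A>0$ is an arbitrary constant. In both propositions $n$ runs through any sequence tending to infinity, and $m=m(n)\le n$.

\begin{prop}\label{trans}
Let $f$ satisfy {\rm(H0)}.
\begin{itemize}
\item[(a)] If $c$ is non-recurrent and lies in the Julia set, and $\zeta\ne c$, then $|Df^m(\xi_0)|\le e^{o(n)}\mathcal D$.
\item[(b)] Let $\zeta$ lie on a repelling orbit $O$, and let $s=s(n)\ge e^{-An}$ tend to $0$. If $\dist(\xi_j,O)\ge s$ for all $j<m$, then $s\le e^{o(n)}\mathcal D$.
\end{itemize}
\end{prop}

\begin{prop}\label{param}
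For almost every $f$, the following hold for all such $c$, $\zeta$ and all $\kappa>0$.
\begin{itemize}
\item[(a)] If $|g_m|\le e^{-\kappa n}$, then $\mathcal D\le e^{o(n)}(|g_m|+e^{-An})$.
\item[(b)] If $|\nabla\xi_m|\ge e^{\kappa n}$ and $\limsup m/n<1$, then every accumulation point of $\delta^{n-m}_{\xi_m}$ lies in the closed convex hull of the measures costless on $\omega(c)$.
\end{itemize}
\end{prop}

\begin{proof}[Proof of Theorem~C]
Let $f$ satisfy (H0) and the conclusions of Proposition~\ref{param}. Critical points which enter $\T$ need no discussion.
\smallskip

\noindent{\bf Condition (H1).} Suppose $\dist(\xi_n,O)<e^{-2\kappa n}$ for infinitely many $n$. For $s\in[e^{-2\kappa n},e^{-\kappa n}]$ let $m(s)\le n$ be the first time at which $\dist(\xi_j,O)<s$. After such a visit the orbit follows $O$ for at least $n/C$ steps, and at all but boundedly many of them it is farther from $O$ than at the visit. So $m(s)$ takes a bounded number of values. Being monotone, it equals a constant $m$ on some interval $[e^{-\gamma n}s,s]$, with $\gamma>0$ independent of $n$.

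Along a subsequence $|g_m|\le e^{-\gamma n}s$ for a fixed $\zeta\in O$. For large $A$, Proposition~\ref{param}(a) gives $\mathcal D\le e^{-\gamma n+o(n)}s$. This contradicts Proposition~\ref{trans}(b).
\smallskip

\noindent{\bf Condition (H2)(a).} Suppose $|\xi_n-c'|\le e^{-2\kappa n}$ for some $c'\in\Cr$ and infinitely many $n$. Then $c'\notin\T$. By Lemma~\ref{return} with $y=c'$, each critical orbit visits $D(c',e^{-\kappa n})$ a bounded number of times in $n$ steps. So the chain of this interval along $\xi_0$ has bounded order.

Lemma~\ref{order} gives $m\le n$, $\zeta\in\Cr$ and $r\geq e^{-A'n}$ such that $|g_m|\le e^{-\gamma n}r$ and $D(\zeta,r)$ pulls back diffeomorphically to $\xi_0$. We have $r\to0$ by Lemma~\ref{shrink}, and $\zeta\ne c$ since $c$ is non-recurrent. The Koebe principle and Propositions~\ref{trans}(a) and \ref{param}(a), with $A$ large, yield
\[r\le e^{o(n)}|Df^m(\xi_0)|\le e^{o(n)}\mathcal D\le e^{-\gamma n+o(n)}r,\]
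which is absurd.
\smallskip

\noindent{\bf Condition (H2)(b).} Let $\delta^n_c\to\nu$ along a subsequence. For rational $\kappa>0$ let $m_\kappa$ be the first time $j$ with $|\nabla\xi_j|\ge e^{\kappa n}$, or $m_\kappa=n$ if there is no earlier one. We may assume that $m_\kappa/n\to\rho_\kappa$ and $\delta_{\xi_0}^{m_\kappa}\to\nu_\kappa$ for every $\kappa$. Then $\nu=\rho_\kappa\nu_\kappa+(1-\rho_\kappa)\nu'_\kappa$, where $\nu_\kappa'$ lies in the required convex hull if $\rho_\kappa<1$, by Proposition~\ref{param}(b). As $\kappa\to0$, $\rho_\kappa$ decreases to a limit $\rho$. If $\rho=0$ we are done.

Suppose $\rho>0$. Since $f$ has a bounded real orbit, it has a real fixed point. Taking this as $\zeta$ in Proposition~\ref{trans}(a) gives $|Df^j(\xi_0)|\le e^{2\kappa n}$ for all $j<m_\kappa$ and large $n$. By (H2)(a), the iterates of $D(\xi_0,e^{-3\kappa n})$ up to time $m_\kappa$ then have bounded distortion and length $o(1)$. Take the image of this interval under $f^{k_n}$, where $k_n\to\infty$ slowly. We obtain a family of type $(\nu_\kappa,w)$, with $w\ge-3\kappa/\rho$, whose orbits are $o(1)$-close to $\omega(c)$. By a diagonal argument, every accumulation point of $\nu_\kappa$ as $\kappa\to0$ is costless on $\omega(c)$. This proves (H2)(b).
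\end{proof}

\subsection{Finite-time transversality}
We prove Proposition~\ref{trans}. For a rational function $q$ put
$(f_*q)(z)=\sum_{f(w)=z}q(w)/f'(w)^2$.
Let $c_k$ be the complex critical points, and $v_k=f(c_k)$. If $q(z)=1/(z-a)$ and $f'(a)\neq0$, then summing the residues of $q(w)/(f'(w)(f(w)-z))$ gives
\begin{equation}\label{push}
f_*q=\frac1{f'(a)(z-f(a))}+\sum_k\frac{q(c_k)}{f''(c_k)(z-v_k)}.
\end{equation}
Let $\partial_k$ denote the derivative with respect to $f$ in the direction of the polynomial $u_k(z)=f'(z)/(f''(c_k)(z-c_k))$. This polynomial equals $1$ at $c_k$ and $0$ at the other critical points. Note that $|\partial_kg_m|\le C|\nabla g_m|$. Put
\[q_m(z)=\sum_{j=0}^{m-1}\frac{Df^{m-j}(\xi_j)}{z-\xi_j}.\]
The chain rule gives $\partial_k\xi_m=Df^m(\xi_0)u_k(c)-q_m(c_k)/f''(c_k)$. Hence by \eqref{push},
\begin{equation}\label{defect}
f_*q_m-q_m=\frac1{z-\xi_m}-\sum_k\frac{\partial_k\xi_m}{z-v_k}.
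\end{equation}
According as $\zeta$ is critical, or periodic with period $\pi$ and multiplier $\Lambda$, put
\[q_\zeta(z)=-\frac1{z-\zeta}\qquad\text{or}\qquad q_\zeta(z)=\frac1{1-\Lambda}\sum_{j=0}^{\pi-1}\frac{Df^{\pi-j}(f^j(\zeta))}{z-f^j(\zeta)}.\]
Then \eqref{defect} holds with $q_\zeta,\zeta$ in place of $q_m,\xi_m$, and $q_\zeta(c_k)=-f''(c_k)\partial_k\zeta$ for $c_k\ne\zeta$. In the periodic case this is the same calculation. In the critical case, $\partial_k\zeta=-u_k'(\zeta)/f''(\zeta)$, and summing residues gives $f_*(1/(z-\zeta))=\sum_k\partial_k\zeta/(z-v_k)$.

Set $q=q_m-q_\zeta$. Fix a large disc $V$, and put $V_i=f^{-i}(V)$, a decreasing sequence. We have
\[f_*q-q=\frac1{z-\xi_m}-\frac1{z-\zeta}-\sum_k\frac{\partial_kg_m}{z-v_k}.\]
The $L^1$ norm of this function on $V$ is at most $C|g_m|\log(C/|g_m|)+C|\nabla g_m|\le Cn\mathcal D$. By a change of variables, $\int_{V_i}|f_*q|\le\int_{V_{i+1}}|q|$. Therefore $\int_{V_i\setminus V_{i+1}}|q|\le Cn\mathcal D$, and
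\begin{equation}\label{L1}
\int_{V\setminus V_i}|q|\le Cin\mathcal D\quad\text{for all }i\geq1.
\end{equation}

To pass from the basin of infinity to the Julia set, we use the following fact.
\begin{itemize}
\item[$(*)$] Let $h_n$ be holomorphic on a fixed disc centered at $a$, with $|h_n|\le e^{Cn}$. Let $\Omega$ be an open set which is non-thin at $a$. If $|h_n(z)|\le e^{o(n)}$ for each $z\in\Omega$ in the disc, then $|h_n(a)|\le e^{o(n)}$.
\end{itemize}
Indeed, the upper semicontinuous regularization of $\limsup\frac1n\log|h_n|$ is subharmonic by the Brelot--Cartan theorem. It is non-positive on $\Omega$, and so at $a$ by the definition of non-thinness. A connected open set is non-thin at every point of its closure \cite[Theorem~3.8.3]{Ran}. So the basin of infinity is non-thin at every point of the Julia set.

In case (a), the poles of $q$ avoid a fixed disc about $c$, and on a smaller disc $|q/\mathcal D|\le e^{Cn}$. By \eqref{L1} and the mean value inequality, $q/\mathcal D=O(n)$ at each point of the disc in the basin of infinity. So $(*)$ gives $|q(c)|\le e^{o(n)}\mathcal D$. If $c=c_k$, then $q(c)=f''(c)(Df^m(\xi_0)-\partial_kg_m)$, and (a) follows.

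In case (b), let $\psi$ be the entire function with $\psi(0)=\zeta$, $\psi'(0)=1$ and $f^\pi(\psi(w))=\psi(\Lambda w)$. The preimage $\Omega$ of the basin of infinity under $\psi$ is non-thin at $0$. Choose $l=O(n)$ such that $|\Lambda|^{-l}$ is comparable to $s$ and $z=\psi(\Lambda^{-l}w)$ satisfies $|z-\zeta|\le s/2$ for $|w|\le1$. The function
\[h_n(w)=s(z-\zeta)q(z)/\mathcal D\]
is holomorphic and bounded by $e^{Cn}$ on the unit disc. For fixed $w\in\Omega$, a disc about $z$ of radius comparable to $s$ leaves $V$ after $\pi l+O(1)$ iterations. So \eqref{L1} gives $|q(z)|=O(n^2\mathcal D/s^2)$, whence $h_n(w)=O(n^2)$. Since $h_n(0)=s\Lambda/((\Lambda-1)\mathcal D)$, assertion (b) follows from $(*)$. \qed

\subsection{Counting in parameter space}
By Fubini's theorem we may work, for each coordinate axis in turn, on a short segment $t\mapsto f_t$ parallel to it, along which $c$ and $\zeta$ are analytic. We take $R$ and $L$ uniform on the segment. A prime on $\xi_j$ or $g_m$ denotes $d/dt$, and
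\[H_j(t)=\max\{1,|\xi'_0(t)|,\dots,|\xi_j'(t)|\}.\]
For orbits in $[-R,R]$ we have $H_j\le e^{C(j+1)}$. In the next lemma $\zeta$ may be any fixed analytic function of $t$.

\begin{lemma}\label{count}
Let $\theta,A>0$. If $m\le n$, $H\ge1$, $h\ge e^{-An}$, $E\subset\R$ is a Borel set and $\Theta$ is a parameter interval of length at most $1/H$, then
\[|\{t\in\Theta\colon|\xi_m|\le R,\ H_m\le H,\ |g_m'|\ge hH,\ g_m\in E\}|\le\frac{Ce^{\theta n}}H\Big(\frac{|E|}h+e^{-n}\Big).\]
\end{lemma}
\begin{proof}
Denote the set by $Z$. Choose $r$ large, then $k$ large, then $\eta$ small. A {\it chart at time $j$} is an interval of length at most $\eta/H$ meeting $Z$ on which, after affine rescaling to $[0,1]$, the derivatives of $\xi_j$ of orders $1,\dots,r$ are at most $\eta$. A bounded number of charts at time $0$ cover $Z$.

On a chart at time $j$, consider $\xi_{j+i}=f_t^i(\xi_j)$ with $i\le k$ and $j+i\le m$. Its rescaled $r$-th derivative is at most $L^k\eta+O(\eta^2)\le2L^k\eta$. Cut the chart into $\lceil(2L^k)^{1/r}\rceil$ equal pieces. On each rescaled piece, the $r$-th derivative is at most $\eta$. So the first derivative is within $\eta$ of a polynomial $p$ of degree at most $r-2$. At points of $Z$ it is at most $\eta$, since $H_m\le H$. The set $\{|p|\le2\eta\}$ thus covers the part of $Z$ in the piece, and has at most $r$ components. On each rescaled component, \eqref{LK} bounds the derivatives of orders $1,\dots,r$ by $C_r'\eta$. A further cut into $\lceil C_r'\rceil$ pieces gives charts at time $j+i$. By the choice of $r$ and $k$, it follows that $Z$ is covered, up to a finite set, by $Ce^{\theta n/2}$ charts at time $m$.

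Charts shorter than $e^{-n}/H$ account for the second term. On any other chart $\omega$, the rescaled derivative of $g_m$ has modulus at least $a=hH|\omega|\ge e^{-(A+1)n}$ at points of $Z$. Cut $\omega$ into $Ce^{(A+1)n/(r-1)}\le Ce^{\theta n/2}$ pieces, on each of which this derivative is within $a/4$ of a polynomial $p$ of degree at most $r-2$. The set $\{|p|\ge a/2\}$ covers the part of $Z$ in the piece and has at most $r$ components. On each of them $g_m$ is injective, so $Z$ meets it in measure at most $|E|/(hH)$.
\end{proof}

Define the {\it profile} of a point $x$ over time $\ell$ to be
\[\big(\delta_x^\ell,\ \{x,f(x),\dots,f^\ell(x)\},\ \lambda_\ell(x)\big).\]
It lies in a compact metric space, the second entry being measured in the Hausdorff metric of $\bar\R$. There is $\Gamma>1$ such that, for orbits staying in $[-R-1,R+1]$, a change of $t$ by at most $\Gamma^{-2\ell}$ changes the profile by $o(1)$ as $\ell\to\infty$, uniformly. We call $y$ {\it $(\theta,\ell)$-typical} if the points whose profiles are within $\theta$ of that of $y$ have measure at least $e^{-\theta\ell}$.

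\begin{lemma}\label{BC}
For almost every $t$ for which the orbit of $c$ is bounded, the following holds. Let $\theta,\kappa,A$ be positive rationals with $\theta$ small, and put $\ell=\lfloor\kappa n/(2\log\Gamma)\rfloor$. For all large $n$ and all $j\le n$:
\begin{itemize}
\item[(a)] $|g_j'|\le e^{\theta n}H_j(|g_j|+e^{-An})$;
\item[(b)] if $H_j\ge e^{\kappa n}$ and $|\xi_j'|\ge e^{-\theta\ell/2}H_j$, then $\xi_j$ is $(\theta,\ell)$-typical for $f_t$.
\end{itemize}
\end{lemma}
\begin{proof}
By the Borel--Cantelli lemma, it suffices to show that each assertion fails with exponentially small measure. There are $O(n^2)$ choices of $j$ and of a power $H$ of $2$ with $H/2\le H_j\le H$. Fix one, and cut the segment into intervals $\Theta$ of length $1/H$.

For (a), fix also one of the $O(n)$ powers $b$ of $2$ with $b/2\le|g_j|+e^{-An}\le b$. Apply Lemma~\ref{count} with $E=[-b,b]$, $h=e^{\theta n}b/4$, and $\theta/2$ in place of $\theta$.

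For (b), pick $t_0\in\Theta$. Let $E$ be the set of $y\in[-R,R]$ such that the points whose $f_{t_0}$-profiles are within $\theta/2$ of that of $y$ have measure less than $e^{-\theta\ell}$. Partitioning the space of profiles into finitely many sets of diameter less than $\theta/2$, we see that $|E|\le Ce^{-\theta\ell}$. Since $|\Theta|\le e^{-\kappa n}\le\Gamma^{-2\ell}$, if $t\in\Theta$ and $\xi_j(t)$ is not $(\theta,\ell)$-typical for $f_t$, then $\xi_j(t)\in E$. Apply Lemma~\ref{count} with $\zeta=0$, $h=e^{-\theta\ell/2}/2$, and $\theta\kappa/(8\log\Gamma)$ in place of $\theta$.
\end{proof}

\subsection{Proof of Proposition~\ref{param}}
The next lemma shows that once the parameter derivative is exponentially large, it stays close to its running maximum.

\begin{lemma}\label{prop}
Let $t$ be as in Lemma~\ref{BC}. Suppose that $f_t$ satisfies {\rm(H0)} and that the orbit of $c$ never enters $\T$. Let $\kappa>0$ be rational, and suppose that $H_j\ge e^{\kappa n}$ holds for the first time at $j=m_0\le n$. Then $|\xi_j'|\ge e^{-o(n)}H_j$ uniformly over $m_0\le j\le n$.
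\end{lemma}
\begin{proof}
At $j=m_0$ we have $|\xi_j'|=H_j$. Since $n/\ell$ is bounded, it is enough to show that if the estimate holds at a time $j=j(n)\in[m_0,n]$, then it holds uniformly on $[j,j+\ell]$.

By Lemma~\ref{BC}(b), for every small $\theta$ the point $\xi_j$ is $(\theta,\ell)$-typical for large $n$. The orbit of $c$ stays at a positive distance from $\T$. So for small $\theta$, points whose profiles are $\theta$-close to that of $\xi_j$ do not enter $\T$ by time $\ell$. If $\lambda_\ell(\xi_j)$ stayed away from $0$ along a subsequence, then Lemma~\ref{rare} would contradict typicality for small $\theta$. Hence $\lambda_\ell(\xi_j)\to0$.

The recursion $\xi'_{i+1}=Df(\xi_i)\xi_i'+O(1)$ gives, for $i\le\ell$,
\[\xi'_{j+i}=Df^i(\xi_j)\Big(\xi_j'+\sum_{l=1}^i\frac{O(1)}{Df^l(\xi_j)}\Big)=(1+o(1))Df^i(\xi_j)\xi_j',\]
because the sum is at most $e^{o(n)}$ while $|\xi_j'|\ge e^{\kappa n-o(n)}$. Using $\lambda_\ell(\xi_j)\to0$ once more, we get $|\xi'_{j+i}|\ge e^{-o(n)}|\xi'_{j+i'}|$ for $0\le i'\le i\le\ell$. The required estimate follows.
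\end{proof}

Almost every $f$ satisfies (H0) and the conclusion of Lemma~\ref{BC} in every coordinate direction, for all $c$ and $\zeta$. Fix such an $f$.

To prove Proposition~\ref{param}(a), suppose that in some direction $H_m\ge e^{\kappa'n}$ along a subsequence, with $\kappa'>0$. Lemma~\ref{prop} gives $|g_m'|\ge|\xi_m'|-C\ge e^{-o(n)}H_m$. Together with Lemma~\ref{BC}(a) this gives $|g_m|\ge e^{-o(n)}$, contrary to the hypothesis. So $H_m=e^{o(n)}$ in every direction, and the assertion follows from Lemma~\ref{BC}(a).

To prove (b), pass to a subsequence along which $H_m\ge e^{\kappa n}$ in a fixed direction. We may decrease $\kappa$ to any small rational number. By Lemmas~\ref{prop} and \ref{BC}(b), for every small $\theta$ and all large $n$, each $\xi_j$ with $m\le j\le n$ is $(\theta,\ell)$-typical. Since $m\to\infty$, these points and their forward orbits are $o(1)$-close to $\omega(c)$. Letting $\theta\to0$ slowly, we see that every accumulation point of $\delta^\ell_{\xi_j}$, with $m\le j=j(n)\le n$, is costless on $\omega(c)$. Now split $[m,n)$ into blocks of length $\ell$ and a shorter remainder. The relative length of the remainder is arbitrarily small if $\kappa$ is small, and (b) follows. This completes the proofs of Proposition~\ref{param}, Theorem~C and Theorem~A. \qed

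\begin{thebibliography}{99}
\bibitem{AM} A. Avila, C. G. Moreira, Statistical properties of unimodal maps: the quadratic family. Ann. of Math. 161 (2005).
\bibitem{Blo} A. M. Blokh, The ``spectral'' decomposition for one-dimensional maps. Dynamics Reported 4 (1995). arXiv:math/9201290.
\bibitem{CRT} Y. M. Chung, J. Rivera-Letelier, H. Takahasi, Large deviation principle in one-dimensional dynamics. Invent. Math. 218 (2019).
\bibitem{Dau} L. Daures, Large deviations for non-irreducible Markov chains on Euclidean spaces. arXiv:2604.21663.
\bibitem{Kat} A. Katok, Lyapunov exponents, entropy and periodic orbits for diffeomorphisms. Publ. Math. IH\'ES 51 (1980).
\bibitem{Kif} Y. Kifer, Large deviations in dynamical systems and stochastic processes. Trans. Amer. Math. Soc. 321 (1990).
\bibitem{Lev} G. Levin, Perturbations of weakly expanding critical orbits. arXiv:1111.6270.
\bibitem{Lyu} M. Lyubich, Almost every real quadratic map is either regular or stochastic. Ann. of Math. 156 (2002).
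\bibitem{dMvS} W. de Melo, S. van Strien, One-Dimensional Dynamics. Springer, 1993.
\bibitem{OP} S. Orey, S. Pelikan, Deviations of trajectory averages and the defect in Pesin's formula for Anosov diffeomorphisms. Trans. Amer. Math. Soc. 315 (1989).
\bibitem{Pal} J. Palis, A global view of dynamics and a conjecture on the denseness of finitude of attractors. Ast\'erisque 261 (2000).
\bibitem{Prz} F. Przytycki, Lyapunov characteristic exponents are nonnegative. Proc. Amer. Math. Soc. 119 (1993).
\bibitem{Ran} T. Ransford, Potential Theory in the Complex Plane. Cambridge University Press, 1995.
\bibitem{Tak} Y. Takahashi, Entropy functional (free energy) for dynamical systems and their random perturbations. In: Stochastic Analysis (Katata/Kyoto, 1982), North-Holland, 1984.
\bibitem{TT} H. Takahasi, M. Tsujii, Existence of large deviations rate function for any $S$-unimodal map. arXiv:1908.07716.
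\bibitem{Tsu} M. Tsujii, A simple proof for monotonicity of entropy in the quadratic family. Ergodic Theory Dynam. Systems 20 (2000).
\bibitem{Yom} Y. Yomdin, Volume growth and entropy. Israel J. Math. 57 (1987).
\bibitem{You} L.-S. Young, Some large deviation results for dynamical systems. Trans. Amer. Math. Soc. 318 (1990).
\end{thebibliography}

\end{document}
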